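\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Vec}{\mathsf{Vec}}
\newcommand{\sVec}{\mathsf{sVec}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\im}{im}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\R}{\mathcal{R}}
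\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\boxtimes}
\newcommand{\ot}{\otimes}

\begin{document}
\title[Finite braid group images]{Finite braid group images beyond fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weakly group-theoretical braided finite tensor category, semisimple or not, has finite braid group images on any number of strands as soon as it has them on two. We also show that a finitely generated braided tensor category of moderate growth with finite braid group images maps onto a braided fusion category. Along the way we find that a finite-dimensional complex Hopf algebra of finite exponent is semisimple.
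\end{abstract}

\maketitle

\section{Introduction}

The braid group $B_n$ acts on the $n$th tensor power of every object of a braided tensor category. The category has {\em property (F)} if all these actions have finite images. Naidu and Rowell \cite{NR} conjectured that a braided {\em fusion} category has this property exactly when its Frobenius-Perron dimension is an integer.

Property (F) was established for group-theoretical braided fusion categories in \cite{ERW}, and for weakly group-theoretical ones by Green and Nikshych \cite{GN}. Li and Ruan \cite{LiR1} extended the latter result to mapping class groups. In the opposite direction, property (F) forces the dimension of a pivotal braided fusion category to be an integer \cite{LiR2}, see also \cite{ABCPT}. All these results assume that the category is semisimple and has finitely many simple objects.

In this paper we remove the semisimplicity assumption from the theorem of Green and Nikshych: {\em a weakly group-theoretical braided finite tensor category has property (F) if and only if the images of $B_2$ are finite} (Theorem~\ref{main thm}). This class, introduced in Definition~\ref{wgt def}, contains the representation categories of the doubles of all finite-dimensional pointed Hopf algebras. For fusion categories the condition on $B_2$ holds automatically, by Vafa's theorem \cite{E}.

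The reason for this result is a converse of Vafa's theorem. Any braided finite tensor category with finite images of $B_2$ admits a braided tensor functor onto a fusion category, and its semisimple objects form a fusion subcategory (Theorem~\ref{finite thm}). To prove it, we use torus knots to obtain congruences $x^\ell\equiv \xi x$ in a quotient of the Grothendieck ring, for infinitely many primes $\ell$. These rule out nilpotent elements. It follows that a finite-dimensional complex Hopf algebra of finite exponent is semisimple (Corollary~\ref{exponent}), which answers a question of Etingof and Gelaki \cite{EG1, EG2}.

We then drop finiteness of the category as well: {\em a finitely generated braided tensor category of moderate growth has property (F) if and only if it admits a braided tensor functor onto a fusion category with property (F)} (Theorem~\ref{growth thm}). This extends Deligne's fiber functor theorem \cite{D} from symmetric categories to categories with property (F). The proof combines an average over many auxiliary strands with the commutator argument behind Jordan's theorem on finite linear groups. Thus the study of property (F) in this generality reduces to fusion categories. We do not settle the Naidu-Rowell conjecture itself.

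The paper is organized in the following way.

Section~\ref{sect prelim} fixes terminology and constructs a substitute for the Frobenius-Perron dimension. In Section~\ref{sect strand} we estimate the invariants of one strand moving around many others.

In Section~\ref{sect deeq} we remove the symmetric center by de-equivariantization.

Sections~\ref{sect unitary} and~\ref{sect simple} show that, under property (F), the resulting category has finitely many simple objects.

Section~\ref{sect K} treats finite tensor categories of finite exponent. It is independent of Sections~\ref{sect strand}, \ref{sect unitary} and~\ref{sect simple}.

The main theorems are deduced in Section~\ref{sect finiteness} and applied to Hopf algebras in Section~\ref{sect Hopf}.

\section{Braided tensor categories of moderate growth}
\label{sect prelim}

The ground field is $\CC$. Our terminology follows \cite{EGNO}. Tensor categories are abelian, locally finite and rigid, with $\End(\one)=\CC$, and tensor functors are exact and faithful. A tensor functor is {\em surjective} if every object of its target is a subquotient of an object in its image. We write $\O(\B)$ for the set of isomorphism classes of simple objects of $\B$ and $K_0(\B)$ for its Grothendieck ring.

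An object $X$ {\em generates} $\B$ if every object is a subquotient of a direct sum of tensor powers of $X$. In this case $\B$ is {\em finitely generated}. It has {\em moderate growth} if $\len(M^{\ot n})$ grows at most exponentially for each object $M$. Finite tensor categories have both properties.

\begin{definition}
\label{wgt def}
We call a finite tensor category {\em weakly group-theoretical} if it is categorically Morita equivalent to a finite tensor category whose semisimple objects form a fusion subcategory that is weakly group-theoretical in the sense of \cite{ENO}.
\end{definition}

For fusion categories this is the usual notion, since the latter is Morita invariant.

Let $\B$ be braided, with braiding $c$. Put $c^2_{X,Y}=c_{Y,X}\circ c_{X,Y}$. Left and right duals in $\B$ are isomorphic, and we denote both by $X^*$. An object $X$ {\em centralizes} $Y$ if $c^2_{X,Y}=\id$, and is {\em transparent} if it centralizes every object. Transparent objects form a symmetric tensor subcategory $\B'$, closed under subquotients. The largest transparent subobject of $M$ is denoted $M^{\tr}$. We call $\B$ {\em almost non-degenerate} if $\B'$ is $\Vec$ or $\sVec$. The odd line in $\sVec$ is denoted $f$.

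We say that $\B$ has {\em finite exponent} if $(c^2_{X,Y})^N=\id$ for some $N\geq 1$ and all $X,Y$. If $\B$ has property (F), then the pure braid group $P_n$ acts on each $X_1\ot\cdots\ot X_n$ through a finite group, as one sees by considering $X_1\oplus\cdots\oplus X_n$.

\begin{remark}
\label{transfer}
Let $\B\to\C$ be a braided tensor functor. If $\C$ has property (F), or has finite exponent, then so does $\B$, by faithfulness. The converses hold if the functor is surjective.
\end{remark}

Deligne's theorem \cite{D} says that a finitely generated symmetric tensor category of moderate growth has a symmetric tensor functor to $\sVec$, unique up to isomorphism. By uniqueness, such a functor also exists on the union of an increasing sequence of these categories.

\begin{lemma}
\label{delta}
Let $\B$ be a finitely generated braided tensor category of moderate growth. There is a ring homomorphism $\delta:K_0(\B)\to\mathbb{R}$ that is positive on non-zero objects.
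\end{lemma}
\begin{proof}
Choose a generator $X$ having $\one$ as a summand, and $\lambda$ larger than the exponential growth rate of $\len(X^{\ot n})$. Let $Q$ be the set of additive maps $\phi:K_0(\B)\to\mathbb{R}$ that are non-negative on objects and satisfy $\phi(\one)=1$ and $\phi(X\ot M)\leq\lambda\phi(M)$ for all $M$. It is convex, and compact for pointwise convergence. It contains a multiple of $M\mapsto\sum_n\lambda^{-n}\len(X^{\ot n}\ot M)$.

By the Schauder-Tychonoff theorem, the self-map $\phi\mapsto\phi(X\ot-)/\phi(X)$ of $Q$ has a fixed point. So for some $\mu$ the compact convex set $\{\phi\in Q\mid\phi(X\ot-)=\mu\phi\}$ is non-empty. Let $\delta$ be an extreme point of it.

For a simple object $Z$ write $[X^{\ot m}]=[Z]+[Z']$ with $Z'$ an object. Then $\mu^m\delta=\delta(Z\ot-)+\delta(Z'\ot-)$. Since $K_0(\B)$ is commutative, both summands are non-negative $\mu$-eigenfunctionals of $X$. Such a functional is zero if it vanishes at $\one$, so extremality gives $\delta(Z\ot-)=\delta(Z)\delta$. Finally, $\delta(Z)\delta(Z^*)\geq\delta(\one)=1$.
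\end{proof}

\section{Invariants of a moving strand}
\label{sect strand}

Let $\B$ and $\delta$ be as in Lemma~\ref{delta}, and let $X$ be a generator. Let $F_n\subset P_{n+1}$ consist of the braids that become trivial when the first strand is deleted. This group acts on $M\ot X^{\ot n}$, naturally in $M$. Its largest fixed subobject $I_n(M)$ contains $M^{\tr}\ot X^{\ot n}$.

\begin{proposition}
\label{invariants}
For every object $M$ we have $\lim_{n\to\infty}\delta(I_n(M))/\delta(X)^n=\delta(M^{\tr})$.
\end{proposition}
\begin{proof}
Let $g=c^2_{X,M}-\id$ and let $Q_n$ be the image of $X\ot I_n(M)$ under $g\ot\id_{X^{\ot n}}$. After conjugation by $c_{M,X}\ot\id$, the action of $F_{n+1}$ on $X\ot M\ot X^{\ot n}$ is generated by $c^2_{X,M}\ot\id$ and $\id_X\ot F_n$. Hence
\[
\delta(I_{n+1}(M))=\delta(X)\,\delta(I_n(M))-\delta(Q_n).
\]
Let $g^\flat:M\to X^*\ot X\ot M$ be adjoint to $g$. It kills a subobject if and only if that subobject centralizes $X$, so its kernel is $M^{\tr}$. Therefore $g^\flat\ot\id$ embeds $I_n(M)/(M^{\tr}\ot X^{\ot n})$ in $X^*\ot Q_n$. It follows that the non-negative numbers $\epsilon_n=\delta(I_n(M))/\delta(X)^n-\delta(M^{\tr})$ satisfy
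\[
\epsilon_{n+1}\leq\Big(1-\frac{1}{\delta(X)\delta(X^*)}\Big)\epsilon_n. \qedhere
\]
\end{proof}

\begin{corollary}
\label{splitting}
If $\B$ has property (F), then $M\mapsto M^{\tr}$ is exact. Moreover, $M=M^{\tr}\oplus M^\perp$, where $M^\perp$ has no transparent composition factors.
\end{corollary}
\begin{proof}
The group $F_n$ acts through finite groups, so the functor $I_n$ is exact. By Proposition~\ref{invariants}, $\delta(M^{\tr})$ is additive in short exact sequences. Hence the left exact functor $M\mapsto M^{\tr}$ is exact, and $M^{\tr}$ accounts for all transparent composition factors of $M$. By duality, so does the largest transparent quotient of $M$. Take $M^\perp$ to be the kernel of the map onto this quotient.
\end{proof}

\section{De-equivariantization}
\label{sect deeq}

Suppose that $\omega:\B'\to\cS$ is a surjective symmetric tensor functor, where $\cS$ is $\Vec$ or $\sVec$. Its right adjoint takes $\one$ to a commutative ind-algebra $A$ in $\B'$, and $\Hom(\one,V\ot A)$ is the even part $\omega(V)_0$ for $V\in\B'$. Since $A$ is transparent, $A$-modules form a braided monoidal category. The free module functor $\Phi(M)=M\ot A$ is braided and monoidal, and
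\begin{equation}
\label{homs}
\Hom_A(\Phi M,\Phi N)=\omega\big((N\ot M^*)^{\tr}\big)_0.
\end{equation}
For fusion categories this is the familiar construction of Brugui\`eres and M\"uger \cite[Section 8.23]{EGNO}.

\begin{proposition}
\label{deeq finite}
If $\B$ is a braided finite tensor category, then the category $\B_A$ of $A$-modules is an almost non-degenerate braided finite tensor category, and $\Phi:\B\to\B_A$ is a surjective braided tensor functor.
\end{proposition}
\begin{proof}
Here $\omega$ exists by Deligne's theorem, $A$ is an object of $\B'$, and $(\B')_A\cong\cS$, see \cite[Section 6]{BN}. In particular, $A$ is a simple algebra. Simple algebras in finite tensor categories are exact \cite[Theorem 7.1]{CSZ}, so $A$-bimodules in $\B$ form a finite tensor category. In it, $\B_A$ is closed under subquotients and tensor products. It is closed under duals because every module is a quotient of a free one. This last fact also shows that $\Phi$ is surjective, and that a module is transparent in $\B_A$ exactly when it is transparent in $\B$.
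\end{proof}

The trace argument in the next proof is due to Etingof and Penneys \cite{EP}.

\begin{proposition}
\label{deeq growth}
Let $\B$ be a finitely generated braided tensor category of moderate growth with property (F). There is a surjective braided tensor functor from $\B$ to a semisimple, almost non-degenerate, finitely generated category $\C$ of moderate growth.
\end{proposition}
\begin{proof}
By Corollary~\ref{splitting}, $\B'$ is generated by the objects $(X^{\ot n})^{\tr}$, where $X$ generates $\B$. So $\omega$ exists. Let $\C$ be the idempotent completion of the category of modules $\Phi M$, $M\in\B$. It is rigid and braided, with finite-dimensional morphism spaces and $\End(\one)=\CC$.

We first show that $\C$ is semisimple. For $a\in\End(\Phi M)$ put
\[
\tau(a)=\mathrm{ev}\circ c_{M,M^*}\circ(a\ot\id)\circ\mathrm{coev}.
\]
By Corollary~\ref{splitting}, composition identifies $\Hom(\Phi N,\one)$ with the dual of $\Hom(\one,\Phi N)=\omega(N^{\tr})_0$. Taking $N=M\ot M^*$, we see that the form $\tau(ba)$ on $\End(\Phi M)$ is non-degenerate. If this algebra has non-zero radical, the last non-zero power of the radical thus contains an element $a$ with $\tau(a)\neq0$ and $a^2=0$.

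Let $\tau_n$ be the functional on $\End(\Phi M^{\ot n})$ that closes the strands one by one as in the definition of $\tau$. Let $a_i$ denote $a$ acting on the $i$th factor. Then $\tau_n(a_ib)=\tau_n(ba_i)$ for all $b$. If a braid $\beta$ takes position $i$ to position $j\neq i$, then
\[
\tau_n(\beta\,a^{\ot n})=\tau_n\Big(a_j\,\beta\prod_{k\neq i}a_k\Big)=\tau_n\Big(\beta\,a_j\prod_{k\neq i}a_k\Big)=0.
\]
Choose a braid $\beta_w$ over each $w\in S_n$. The matrix $\tau_n(\beta_w^{-1}\beta_{w'}a^{\ot n})$ is $\tau(a)^n$ times the identity, so the $\beta_w$ are linearly independent. Hence $n!\leq\dim\End_\B(M^{\ot n})\leq\len(M^{\ot n})^2$, contrary to moderate growth.

So $\C$ is a semisimple tensor category. By \eqref{homs} and Corollary~\ref{splitting}, $\Phi$ is a tensor functor. It is surjective by construction, so $\C$ is finitely generated.

An idempotent of $\Phi M$ with transparent image is a morphism $M\to M\ot A$ that factors through $M^{\tr}\ot A$. Thus $\C'$ consists of the summands of objects $\Phi V$ with $V\in\B'$, and $\C'\cong\cS$.

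Finally, let $V\in\B'$. By Schur-Weyl duality, $\omega(V)^{\ot k}$ contains an irreducible $S_k$-module of dimension at least $(\dim\omega(V))^k$ divided by a polynomial in $k$. The length of $V^{\ot k}$ is at least this dimension, so $\dim\omega(V)\leq\limsup_k\len(V^{\ot k})^{1/k}$. Applying this to $V=((M\ot M^*)^{\ot n})^{\tr}$ shows that $\dim\End(\Phi M^{\ot n})$ grows at most exponentially.
\end{proof}

\section{A unitary category of tangles}
\label{sect unitary}

In this section and the next, $\C$ is a semisimple, almost non-degenerate, finitely generated braided tensor category of moderate growth with property (F). Fix $\delta$ as in Lemma~\ref{delta}. Fix also a finite set $\Lambda$ of simple objects, closed under duality, such that $X=\one\oplus\bigoplus_{s\in\Lambda}s$ generates $\C$.

For sequences of morphisms $a_n,b_n:M\ot X^{\ot n}\to N\ot X^{\ot n}$ we write $a_n\approx b_n$ if
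\[
\delta(\im(a_n-b_n))/\delta(X)^n\to0.
\]
This relation respects sums and compositions. For a fixed morphism $a$, the relation $a\ot\id\approx0$ implies $a=0$.

Let $Y$ be simple. With $\tau$ as in the previous proof, $\tau(\id_Y)\neq0$ by semisimplicity. If $\C'=\sVec$, then $\tau(\id_{f\ot Y})=-\tau(\id_Y)$, so $f\ot Y\not\cong Y$. In either case $(Y\ot Y^*)^{\tr}=\one$. Let $e_Y$ be the projection of $Y\ot Y^*$ onto $\one$, and let $p_n(Y)$ be the average of the finite image of $F_n$ on $(Y\ot Y^*)\ot X^{\ot n}$. Then $p_n(Y)-e_Y\ot\id$ is an idempotent, and Proposition~\ref{invariants} gives
\begin{equation}
\label{approx}
p_n(Y)\approx e_Y\ot\id.
\end{equation}

\begin{proposition}
\label{unitary}
There is a rigid $C^*$-tensor category $\U$ with simple unit and unitary braiding, generated by a self-dual object containing $\one$, and a faithful braided monoidal functor $\U\to\C$ taking this object to $X$.
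\end{proposition}
\begin{proof}
Choose non-zero morphisms $u_s:\one\to s\ot s^*$, $s\in\Lambda$, such that $c\circ u_s$ is a root of unity times $u_{s^*}$. This is possible by property (F). Let $v_s$ be the left inverse of $u_s$, so that $u_sv_s=e_s$. Consider the linear monoidal category whose objects are words in $\Lambda$ and whose morphisms are those of $\C$ generated by $c^{\pm1}$, $u_s$ and $v_s$. For a formal expression $a$ in these generators, define $a^\star$ by reversing compositions, conjugating scalars, and setting $c^\star=c^{-1}$, $u_s^\star=v_s$, $v_s^\star=u_s$. We claim that
\begin{equation}
\label{star}
a=0\ \Longrightarrow\ a^\star=0,\qquad\qquad\sum_ia_i^\star a_i=0\ \Longrightarrow\ a_i=0\text{ for all }i.
\end{equation}

Finitely many expressions with a common source pass through finitely many words $x$. There is one word $w$ in which all of them embed by inserting morphisms $u_s$ and braiding. By naturality, the insertions can be made first and at the left end. Hence two such embeddings of $x$ differ by a root of unity and a color-preserving braid on $w$.

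A {\em metric} on an object $M$ is a choice of inner products on the spaces $\Hom(S,M)$, $S\in\O(\C)$. Metrics define adjoints $a^\dagger$, and $\delta(\im a^\dagger)=\delta(\im a)$. For each $n$ choose a metric on $w\ot X^{\ot n}$ invariant under the finite image of the color-preserving braids, and pull it back to each $x\ot X^{\ot n}$. The result does not depend on the embedding. Thus braidings between our words are unitary and insertions of $u_s$ are isometries. Pure braids on $x\ot X^{\ot n}$ are unitary too, since they extend to $w\ot X^{\ot n}$.

In particular, $\id\ot p_n(s)$ is self-adjoint when a word ends in $s\,s^*$. Any adjacent pair $s\,s^*$ can be braided to that position. Omitting identity factors, we get from \eqref{approx} that $(u_sv_s)^\dagger\approx u_sv_s$, and so
\[
v_s^\dagger=(u_sv_s)^\dagger u_s\approx u_s.
\]
Therefore $(a\ot\id)^\dagger\approx a^\star\ot\id$ for each of our expressions. The first implication in \eqref{star} follows. So does the second, because the kernel of $\sum_ib_i^\dagger b_i$ is contained in the kernel of each $b_i$.

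A finite-dimensional $*$-algebra in which $a^\star a=0$ implies $a=0$ is a $C^*$-algebra. Adding direct sums and images of projections, we obtain a $C^*$-tensor category $\U$ with unitary braiding. It is rigid, since $v_s$ and a suitable multiple of $u_{s^*}$ are the evaluation and coevaluation of a duality.
\end{proof}

\section{Counting simple objects}
\label{sect simple}

We denote the generator of $\U$ by $X$ again. Let $\mathrm{Tr}$ be the standard positive trace of $\U$, let $d_Z=\mathrm{Tr}(\id_Z)$, and put $d=d_X$. Longo and Roberts \cite[Theorem 5.31]{LR} proved that a rigid $C^*$-tensor category with a unitary braiding is amenable. This means that the fusion matrix of $X$ has norm $d$, that is,
\begin{equation}
\label{amenable}
\lim_{k\to\infty}\big(\dim\Hom_\U(\one,X^{\ot2k})\big)^{1/2k}=d.
\end{equation}
Define probability measures on $\O(\U)$ by $\mu_n(Z)=d^{-n}d_Z\dim\Hom_\U(Z,X^{\ot n})$.

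\begin{lemma}
\label{near}
There is $\kappa>0$ such that the set $\{Z\in\O(\U):\|c^2_{Z,X}-\id\|<1/2\}$ has $\mu_n$-measure at least $\kappa$ for all even $n$.
\end{lemma}
\begin{proof}
For simple $Z$, the function $s_Z(M)=\mathrm{Tr}(c^2_{Z,M})/d_Z$ is a character of $K_0(\U)$. Since $X$ is self-dual and contains $\one$, the number $s_Z(X)$ is real and lies in $[2-d,d]$. Computing $d^{-n}\,\mathrm{Tr}(c^2_{X^{\ot n},X^{\ot2k}})$ in two ways, we get for even $n$
\[
\sum_Z\mu_n(Z)\,s_Z(X)^{2k}=\sum_Z d_Z\dim\Hom(Z,X^{\ot2k})\Big(\frac{s_Z(X)}{d}\Big)^n\geq\dim\Hom(\one,X^{\ot2k}).
\]
Let $\epsilon=1/(8d)$. By \eqref{amenable}, the right side exceeds $(d-\epsilon)^{2k}$ for some $k$. Hence the measure of $\{Z:s_Z(X)>d-\epsilon\}$ has a positive lower bound independent of the even number $n$.

Let $Z$ belong to this set and let $\lambda$ be an eigenvalue of the unitary $c^2_{Z,X}$. By Frobenius reciprocity, every non-zero subobject of $Z\ot X$ has dimension at least $d_Z/d$. So $(1-\mathrm{Re}\,\lambda)/d\leq d-s_Z(X)<\epsilon$, which gives $|1-\lambda|<1/2$.
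\end{proof}

The following lemma of Frobenius is the main step in the proof of Jordan's theorem.

\begin{lemma}
\label{Frobenius}
In a finite group of unitary operators, the elements at operator norm distance less than $1/2$ from the identity commute with each other.
\end{lemma}
\begin{proof}
Let $a,b_0$ be two such elements and put $b_{k+1}=ab_ka^{-1}b_k^{-1}$. Then $\|b_{k+1}-1\|\leq2\|a-1\|\,\|b_k-1\|$, so $b_k=1$ for large $k$. Suppose that $a$ commutes with $b_{k+1}$, hence with $b_kab_k^{-1}$. For each spectral projection $p$ of $a$, the projections $p$ and $b_kpb_k^{-1}$ commute and are at distance less than $1$, so they coincide. Thus $a$ commutes with $b_k$. Now descend to $k=0$.
\end{proof}

\begin{lemma}
\label{invertible}
If $\|c^2_{Z,X}-\id\|<1/2$, then the image of $Z$ in $\C$ is a sum of invertible objects.
\end{lemma}
\begin{proof}
Let $Y$ be a simple summand of this image. The eigenvalues of $c^2_{X,Y}$ are at distance less than $1/2$ from $1$. By duality the same holds for $c^2_{X,Y^*}$. Choose a metric on $X\ot Y\ot Y^*\ot X^{\ot n}$ invariant under the pure braid group. By Lemma~\ref{Frobenius}, the conjugates of the standard generators linking an $X$-strand with the $Y$-strand or the $Y^*$-strand generate an abelian group. This group contains $c^2_{X,Y}\ot\id$, and also the image of the group $F_n$ that moves $Y\ot Y^*$ around the last $n$ strands. So $c^2_{X,Y}\ot\id$ commutes with $\id_X\ot p_n(Y)$.

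By \eqref{approx}, $c^2_{X,Y}\ot\id_{Y^*}$ commutes with $\id_X\ot e_Y$. Therefore
\[
(c^2_{X,Y}\ot\id_{Y^*})\circ(\id_X\ot\mathrm{coev}_Y)=g\ot\mathrm{coev}_Y
\]
for some $g\in\End(X)$, that is, $c^2_{X,Y}=g\ot\id_Y$. The same applies to $Y^*$, so $c^2_{X,Y\ot Y^*}=h\ot\id$ for some $h\in\End(X)$. Restriction to $\one\subset Y\ot Y^*$ shows that $h=\id$. Hence $Y\ot Y^*=(Y\ot Y^*)^{\tr}=\one$.
\end{proof}

\begin{proposition}
\label{is fusion}
$\C$ is a fusion category.
\end{proposition}
\begin{proof}
Let $\cP$ be the tensor subcategory of $\U$ formed by the objects that become sums of invertible objects in $\C$. For $Z\in\O(\U)$ let $Z\cP$ be the set of simple summands of the objects $Z\ot P$, $P\in\cP$. These cosets partition $\O(\U)$. By Lemmas~\ref{near} and~\ref{invertible}, $\mu_n(\O(\cP))\geq\kappa$ for even $n$.

Give the commutative algebra $K_0(\U)\ot\mathbb{R}$ the submultiplicative norm $\|\sum a_Z[Z]\|=\sum|a_Z|d_Z$. Put $x=[X]/d$, so that $x^n$ represents $\mu_n$. Fix $Z$ and put $z=[Z]/d_Z$. Some $X^{\ot m}$ contains both $\one$ and $Z$, so $x^m=\alpha\frac{1+z}{2}+(1-\alpha)y$ with $0<\alpha<1$ and $\|y\|=1$. We have
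\[
\Big\|(1-z)\Big(\frac{1+z}{2}\Big)^j\Big\|\leq2^{-j}\sum_i\Big|\binom ji-\binom j{i-1}\Big|\longrightarrow0\qquad(j\to\infty).
\]
Expanding powers of $x^m$ binomially, we get $\|(1-z)x^n\|\to0$. For even $n$, the measure represented by $zx^n$ gives $Z\cP$ mass at least $\kappa$. Hence $\liminf_n\mu_{2n}(Z\cP)\geq\kappa$, and there are at most $1/\kappa$ cosets.

Let $\Pi$ be the abelian group of invertible objects of $\C$. We have shown that $\O(\C)=\Pi\cdot T$ for a finite set $T$ containing $\one$. The simple summands of the objects $X\ot t$, $t\in T$, lie in $\Pi_0\cdot T$ for some finitely generated subgroup $\Pi_0\subset\Pi$. Since $X$ generates $\C$, induction gives $\O(\C)=\Pi_0\cdot T$. For $\pi\in\Pi$ the automorphism $c^2_{\pi,X}$ has finite order, so some power of $\pi$ is transparent. As $\C'$ is $\Vec$ or $\sVec$, the element $\pi$ has finite order. Thus $\Pi_0$ is finite.
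\end{proof}

\section{Grothendieck rings of categories of finite exponent}
\label{sect K}

In this section $\B$ is an almost non-degenerate braided finite tensor category of finite exponent. We will show that it is semisimple.

First we pass to the ribbon extension of Reshetikhin and Turaev \cite{RT}. Define a natural automorphism $u$ of $\id_\B$ by $\mathrm{ev}_X\circ c^2_{X^*,X}=\mathrm{ev}_X\circ(\id\ot u_X^{-1})$. It has finite order because $c^2$ does. Let $\R$ be the category of pairs $(X,t)$ with $t\in\Aut(X)$ and $t^2=u_X$, with tensor product
\[
(X,t)\ot(Y,t')=\big(X\ot Y,\ c^2_{X,Y}\circ(t\ot t')\big).
\]
It is a ribbon finite tensor category with twist $\theta_{(X,t)}=t$, equivalent to $\B\oplus\B$ as an abelian category. Fix $N$ with $\theta^N=\id$.

The category $\R'$ is semisimple. Its simple objects form a group $\Gamma$, which consists of $(\one,\pm1)$ and, if $\B'=\sVec$, of $(f,\pm1)$. Their dimensions are $\pm1$, and $\dim(f,1)=-1$. Put
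\[
e=\frac1{|\Gamma|}\sum_{g\in\Gamma}\dim(g)[g],\qquad K=e\,K_0(\R),\qquad K_\CC=K\ot\CC.
\]
Then $K$ is a commutative ring with unit $e$, free of finite rank over $\mathbb{Z}$.

For $a\in\End(M)$ let $[M,a]=\sum_\lambda\lambda\,[M_\lambda]\in K_0(\R)\ot\CC$, where the $M_\lambda$ are the generalized eigenobjects of $a$. Partial traces are additive in exact sequences. So there is an algebra homomorphism
\[
W:K_0(\R)\ot\CC\to\End(\id_\R)
\]
such that $W([M,a])_Y$ is the partial trace over $M$ of $c^2_{Y,M}\circ(\id_Y\ot a)$. Note that $W(e)=\id$.

\begin{lemma}
\label{injective}
$W$ is injective on $K_\CC$.
\end{lemma}
\begin{proof}
The center $\Z=\Z(\R)$ is pivotal and factorizable. We use two results of Shimizu about such categories. First, the analogous homomorphism $\widehat W:K_0(\Z)\ot\CC\to\End(\id_\Z)$ is injective. Indeed, it is the composition of the internal character map, which is injective \cite[Section 4]{Sh1}, with the bijective Drinfeld map. Second, every tensor subcategory of $\Z$ closed under subquotients equals its double centralizer \cite[Section 4]{Sh2}.

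Let $\R^+,\R^-\subset\Z$ be the two standard copies of $\R$. Each is the centralizer of the other, and their intersection is $\R'$. Hence the subcategory $\T$ that they generate is the centralizer of $\Gamma$.

Let $x\in K_\CC$ satisfy $W(x)=0$, and view $x$ in $K_0(\R^+)\ot\CC$. Since $\R^+$ centralizes $\R^-$, the endomorphism $\widehat W(x)$ vanishes on all $Y\ot Z$ with $Y\in\R^+$, $Z\in\R^-$. So it vanishes on $\T$. On any object, $\widehat W(e)$ is the average of the monodromies with the elements of $\Gamma$, so its image lies in $\T$. Therefore $\widehat W(x)=\widehat W(x)\widehat W(e)=0$, and $x=0$.
\end{proof}

The next proof reduces the trace of a cyclic rotation modulo its prime order, an idea used in \cite{KSZ} to prove Cauchy's theorem for semisimple Hopf algebras.

\begin{lemma}
\label{reduced}
$K_\CC$ has no non-zero nilpotent elements.
\end{lemma}
\begin{proof}
Let $X\in\O(\R)$ and let $\ell\equiv1\pmod{N^2}$ be a prime. On $X^{\ot\ell}$ consider $\rho=(\sigma_1\cdots\sigma_{\ell-1})^N$, where the $\sigma_i$ are the elementary braids. The full twist $(\sigma_1\cdots\sigma_{\ell-1})^\ell$ acts by $\theta_{X^{\ot\ell}}\theta_X^{-\ell}$, so $\rho^\ell=\id$.

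The closure of $\rho$ is the $(\ell,N)$ torus knot. Its braid axis is the core of one of the two solid tori bounded by the torus in $S^3$. Color the knot by $X$ and the axis by an object $Y$, and cut the axis open. The value of the resulting tangle is $W([X^{\ot\ell},\rho])_Y$.

Now use the core of the other solid torus as a braid axis. The same two-component link becomes the closure of $\beta^\ell$, where $\beta=\sigma_1^2\sigma_2\cdots\sigma_N$ acts on $Y\ot X^{\ot N}$ by rotating the $X$-strands around the $Y$-strand through the angle $2\pi/N$. Since $\beta^N$ is the full twist, $\beta^{N^2}$ acts trivially, so $\beta^\ell$ acts as $\beta$. The closure of $\beta$ is the Hopf link. In all these diagrams the $Y$-strand has framing zero, and a change of framing of the other component contributes a power of the scalar $\theta_X$. Thus
\[
W([X^{\ot\ell},\rho])=\xi\,W([X])
\]
for an $N$th root of unity $\xi$.

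Put $x=e[X]$. By Lemma~\ref{injective}, $e[X^{\ot\ell},\rho]=\xi x$ in $K\ot\mathbb{Z}[\zeta_{\ell N}]$. Modulo a prime over $\ell$, all eigenvalues of $\rho$ become $1$. Hence
\[
x^\ell=\xi x\quad\text{in }K\ot\overline{\mathbb{F}}_\ell.
\]
The polynomial $t^\ell-\xi t$ is separable, so the integer matrix $L$ of multiplication by $x$ is diagonalizable modulo infinitely many primes $\ell$. Let $q$ be the square-free part of its characteristic polynomial. The nilpotent matrix $q(L)$ vanishes modulo all these primes, so $q(L)=0$ and $L$ is diagonalizable over $\CC$. The commutative algebra $K_\CC$ is spanned by the elements $e[X]$, and the lemma follows.
\end{proof}

\begin{lemma}
\label{free}
If $\B'=\sVec$, then $f\ot X\not\cong X$ for all $X\in\O(\B)$.
\end{lemma}
\begin{proof}
Regard morphisms $f\ot M\to M'$ as odd morphisms from $M$ to $M'$. Odd endomorphisms of different tensor factors anticommute, and braids permute them. Suppose that a simple object $X$ has an odd automorphism $\gamma$, normalized by $\gamma^2=\id$.

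Let $\widetilde\B$ be the de-equivariantization of $\B\bt\B$ by the Tannakian subcategory generated by $f\bt f$. It has finite exponent and symmetric center $\sVec$, so Lemma~\ref{reduced} applies to it. In the rest of this proof $\R$, $\Gamma$ and $e$ refer to $\widetilde\B$.

The image $M$ of $X\bt X$ in $\widetilde\B$ has anticommuting odd involutions $\gamma_1,\gamma_2$, one from each factor. The algebra $\End(M)$ has a basis consisting of $\id$ and the involution $\varepsilon=i\gamma_1\gamma_2$. As an object of $\B\bt\B$, the module $M$ has length two. So the eigenobjects of $\varepsilon$ are simple and non-isomorphic. They are interchanged by $\gamma_1$, hence have the form $S$ and $f\ot S$.

Lift $M$ to $\R$ with a scalar $t$. Then $S$ has trivial stabilizer in $\Gamma$, so
\[
e[M,\varepsilon]=e[S]-e[(f,1)\ot S]=2e[S]\neq0.
\]
The automorphism $c_{X,X}\bt\id$ of $M\ot M$ commutes with $c^2_{M,M}$, so it is a morphism in $\R$. Up to sign, $\varepsilon\ot\varepsilon$ is a product of four anticommuting involutions. Conjugation by $c_{X,X}\bt\id$ interchanges two of them and fixes the others, so it negates $\varepsilon\ot\varepsilon$. Therefore $[M,\varepsilon]^2=[M\ot M,\varepsilon\ot\varepsilon]=0$, contradicting Lemma~\ref{reduced}.
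\end{proof}

For factorizable categories it is known that semisimplicity of the linearized Grothendieck ring implies semisimplicity of the category \cite{CW, GR}. We need a variant that allows a symmetric center.

\begin{proposition}
\label{semisimple}
An almost non-degenerate braided finite tensor category of finite exponent is semisimple.
\end{proposition}
\begin{proof}
By Lemma~\ref{free}, $\Gamma$ acts freely on $\O(\R)$, so $\dim K_\CC$ is the number of $\Gamma$-orbits. Each simple object $Y$ defines a character $s_Y$ of $K_\CC$ by $W(x)_Y=s_Y(x)\,\id_Y$, and $s_Y$ depends only on the orbit of $Y$. If $s_Y(x)=0$ for all $Y$, then $W(x)$ is nilpotent, and $x=0$ by Lemmas~\ref{injective} and~\ref{reduced}. Counting dimensions, we conclude that distinct orbits give distinct characters.

Let $P$ be the projective cover of $\one$ in $\R$. It is indecomposable, so $W(x)_P$ has a single eigenvalue. Every composition factor $Y$ of $P$ thus satisfies $s_Y=s_\one$ and belongs to $\Gamma$. It follows that $c^2_{P,Z}$ is unipotent for every $Z$. Having finite order, it is the identity. So $P$ lies in the semisimple category $\R'$, and $P=\one$. Hence $\R$ is semisimple, and so is $\B$.
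\end{proof}

\section{The finiteness results}
\label{sect finiteness}

\begin{theorem}
\label{growth thm}
A finitely generated braided tensor category of moderate growth has property (F) if and only if it admits a surjective braided tensor functor to a braided fusion category with property (F).
\end{theorem}
\begin{proof}
Sufficiency is Remark~\ref{transfer}. For necessity, take the category $\C$ of Proposition~\ref{deeq growth}. It has property (F) by the same remark, and is a fusion category by Proposition~\ref{is fusion}.
\end{proof}

\begin{remark}
Neither hypothesis can be omitted. Deligne's category $\Rep(GL_t)$, $t\notin\mathbb{Z}$, is finitely generated and symmetric, but grows too fast to have a tensor functor to a fusion category. The pointed category attached to a non-degenerate quadratic form on $\bigoplus_{p\text{ prime}}\mathbb{Z}/p\mathbb{Z}$ has moderate growth and property (F), but does not have finite exponent.
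\end{remark}

\begin{theorem}
\label{finite thm}
For a braided finite tensor category $\B$ the following are equivalent:
\begin{enumerate}
\item[(i)] the image of $B_2$ in $\Aut(X\ot X)$ is finite for every object $X$;
\item[(ii)] $\B$ has finite exponent;
\item[(iii)] $\B$ admits a surjective braided tensor functor to a braided fusion category.
\end{enumerate}
When they hold, the semisimple objects of $\B$ form a fusion subcategory $\B_0$, and $\B$ has property (F) if and only if $\B_0$ does.
\end{theorem}
\begin{proof}
Applying (i) to a projective generator gives (ii). Propositions~\ref{deeq finite} and~\ref{semisimple}, with Remark~\ref{transfer}, show that (ii) implies (iii). Braided fusion categories have finite exponent \cite{E}, so (iii) implies (i).

Assume these conditions, so that $\C=\B_A$ is a fusion category. By \eqref{homs}, the functor $M\mapsto M^{\tr}$ is exact. Through $\omega$, the category $\B'$ is identified with $\Rep(G\ltimes V,z)$, where $G$ is a finite group, $V$ is a purely odd representation of $G$, and the central element $z\in G$ acts by parity \cite[Section 9.11]{EGNO}. If $V=0$, then $\Hom_\B(\one,M)=\omega(M^{\tr})^G$ is exact in $M$, so $\B$ is semisimple and we are done. Suppose that $V\neq0$. Then $\C'=\sVec$.

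The superspace $H(M,N)=\omega((N\ot M^*)^{\tr})$ consists of the even and odd morphisms from $\Phi M$ to $\Phi N$. The supergroup $G\ltimes V$ acts on these spaces and fixes the morphisms of $\B$. Each $v\in V$ acts as an odd derivation of both composition and tensor product. Since $\C$ is semisimple, Lemma~\ref{free} shows that $H(M,M)$ is a product of matrix superalgebras $\End(\CC^{p|q})$. So $v$ acts on it as the supercommutator with a unique odd element $v_M$. Applying this to $M\oplus N$, we get
\[
v\cdot a=v_N\,a-(-1)^{|a|}a\,v_M,\qquad a\in H(M,N).
\]

It follows that $v_{M\ot N}-v_M\ot\id-\id\ot v_N$ is natural with respect to the morphisms of $\C$. It is therefore a Davydov-Yetter $2$-cocycle of $\C$ with coefficients in $f$. The Davydov-Yetter cohomology of a fusion category with coefficients in its center vanishes in positive degrees \cite[Corollary 3.18]{GHS}, and by Lemma~\ref{free} there are no non-zero $1$-cochains. Hence
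\begin{equation}
\label{primitive}
v_{M\ot N}=v_M\ot\id+\id\ot v_N.
\end{equation}
The derivations $v,v'\in V$ anticommute, so $v_Mv'_M+v'_Mv_M$ defines a natural endomorphism of $\id_\C$. By \eqref{primitive}, it comes from a homomorphism of the finite universal grading group of $\C$ to $(\CC,+)$. So it is zero.

Consequently the map $v\mapsto v_M$ is equivariant for $G\ltimes V$. It defines a morphism $V\ot M\to M$ in $\B$, natural in $M$. A sufficiently high iterate of this morphism is zero, because the $v_M$ anticommute. Hence the morphism vanishes when $M$ is simple.

The objects on which it vanishes form a tensor subcategory $\B_0$, by \eqref{primitive}. This subcategory is closed under subquotients and contains all simple objects. For $M\in\B_0$ the action of $V$ on $H(\one,M)$ is zero, so $\Hom_\B(\one,M)=H(\one,M)^G$ is exact in $M\in\B_0$. Thus $\B_0$ is semisimple, and it consists precisely of the semisimple objects of $\B$. Both $\B$ and $\B_0$ map surjectively to $\C$, so Remark~\ref{transfer} completes the proof.
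\end{proof}

\begin{theorem}
\label{main thm}
A weakly group-theoretical braided finite tensor category $\B$ has property (F) if and only if the image of $B_2$ in $\Aut(X\ot X)$ is finite for every object $X$.
\end{theorem}
\begin{proof}
Suppose that the images of $B_2$ are finite. By Theorem~\ref{finite thm}, it is enough to show that $\B_0$ has property (F). Let $\A$ be Morita equivalent to $\B$, with its semisimple objects forming a weakly group-theoretical fusion category $\A_0$. Consider the tensor functor
\[
\B_0\subset\B\to\Z(\B)\cong\Z(\A)\to\A.
\]
Surjective tensor functors preserve projective objects \cite[Theorem 6.1.16]{EGNO}. So the image of this functor is semisimple and lies in $\A_0$. Restricting half-braidings to $\A_0$ gives a braided tensor functor $\B_0\to\Z(\A_0)$. The category $\Z(\A_0)$ is a weakly group-theoretical braided fusion category \cite{ENO}, so it has property (F) by \cite[Theorem 7.2]{GN}. By Remark~\ref{transfer}, so does $\B_0$. The converse is clear.
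\end{proof}

\section{Example: Braid group representations from Hopf algebras}
\label{sect Hopf}

The exponent of a finite-dimensional Hopf algebra $H$, in the sense of Etingof and Gelaki, equals the order of $R_{21}R$, where $R$ is the universal $R$-matrix of the double $D(H)$ \cite{EG1}. They proved that it is finite when $H$ is semisimple.

\begin{corollary}
\label{exponent}
A finite-dimensional complex Hopf algebra has finite exponent if and only if it is semisimple.
\end{corollary}
\begin{proof}
The category $\Rep(D(H))$ is non-degenerate. If $H$ has finite exponent, then $D(H)$ is semisimple by Proposition~\ref{semisimple}, and hence so is its Hopf subalgebra $H$.
\end{proof}

\begin{corollary}
Let $(H,R)$ be a finite-dimensional quasitriangular Hopf algebra. Suppose that $H$ is pointed, or that $\dim H=p^aq^b$ for primes $p,q$. Then $\Rep(H)$ has property (F) if and only if $R_{21}R$ has finite order.
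\end{corollary}
\begin{proof}
Necessity is seen on the regular representation. Suppose that $R_{21}R$ has finite order. The category $\Rep(H)$ is Morita equivalent to the category of $H$-comodules, so the pointed case follows from Theorem~\ref{main thm}. In the other case, Theorem~\ref{finite thm} shows that $H/\mathrm{Rad}(H)$ is a quotient Hopf algebra. Its dimension divides $p^aq^b$, so $\B_0=\Rep(H/\mathrm{Rad}(H))$ is weakly group-theoretical \cite{ENO}. It has property (F) by \cite{GN}, and Theorem~\ref{finite thm} applies again.
\end{proof}

\begin{example}
Both alternatives in Theorem~\ref{main thm} occur among non-semisimple categories. Let $H_4$ be Sweedler's triangular Hopf algebra and let $G$ be a finite group. Then $\Rep(H_4\ot D(G))$ has property (F). The small quantum group $u_q(\mathfrak{sl}_2)$, for $q$ of odd order at least $3$, is pointed, factorizable and not semisimple. Its representation category is weakly group-theoretical, and $B_2$ has infinite image on the square of the regular representation.
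\end{example}

Theorem~\ref{growth thm} also applies to Hopf algebras of infinite dimension.

\begin{corollary}
Let $M$ be a finite-dimensional Yetter-Drinfeld module over a Hopf algebra with bijective antipode. Suppose that $B_n$ has finite image on $(M\oplus M^*)^{\ot n}$ for all $n$. Then there is an object $Y$ of a braided fusion category such that, for all $n$, the actions of $B_n$ on $M^{\ot n}$ and $Y^{\ot n}$ have the same kernel. In particular, the order of the full twist on $M^{\ot n}$ is bounded independently of $n$.
\end{corollary}
\begin{proof}
The tensor category generated by $M\oplus M^*$ has moderate growth and property (F). Let $Y$ be the image of $M$ under the functor of Theorem~\ref{growth thm}, which is faithful. The full twist on $Y^{\ot n}$ is the product of the commuting operators $c^2_{Y^{\ot k},Y}\ot\id$, $1\leq k<n$. So its order divides the exponent of the fusion category.
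\end{proof}

\end{document}
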